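\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\De}{\Delta}
\newcommand{\de}{\delta}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\I}{\infty}
\newcommand{\lec}{\lesssim}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\EQ}[1]{\begin{equation}\begin{split}#1\end{split}\end{equation}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\begin{document}

\title[Blow-up for the 4D Zakharov system]{Blow-up for the 4D Zakharov system up to the ground state energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

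\begin{abstract}
We consider solutions of the four dimensional Zakharov system in the energy space whose energy is at most that of the ground state and whose wave mass exceeds that of the ground state. We prove that all such radial solutions blow up in finite time, and that, with no symmetry or decay assumption, none of them is global and bounded. Guo and Nakanishi proved the latter for radial solutions strictly below the ground state. Together with the scattering theorem of Candy and Nakanishi, this removes the radial symmetry from their dichotomy. The main new ingredient is that a bounded solution interacts, during a time $T$, essentially on $O(T)$ unit balls, even if it concentrates at small scales. We adapt a virial weight to those balls by means of the heat flow. For the radial case we use the shrinking radius argument of Liu.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
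\subsection{The Zakharov system in four dimensions}
We study large solutions of the Zakharov system on $\R^4$. With $D:=\sqrt{-\De}$, its first order form is
\EQ{\label{Zak}
 (i\p_t-\De-\re N)u=0,\qquad (i\p_t+D)N=D|u|^2,}
for $u,N:I\times\R^4\to\mathbb C$. The Cauchy problem is locally wellposed in the energy space $H^1\times L^2$, and the flow conserves
\[
 M:=\int|u|^2dx,\qquad E=E_Z(u,N):=\int|\na u|^2+\tfrac12|N|^2-(\re N)|u|^2\,dx.
\]
The Aubin--Talenti function $W:=(1+|x|^2/8)^{-1}$ solves $-\De W=W^3$, so $(W,W^2)$ is a static solution, called the ground state. Note that $W\notin L^2$. Writing $\|\cdot\|_p$ for the norm of $L^p(\R^4)$, we put
\[
 S:=\|\na W\|_2^2=\|W^2\|_2^2,\quad\text{so that}\quad E_Z(W,W^2)=S/2.
\]

Guo and Nakanishi \cite[Theorem 1.1]{GN} classified the radial solutions with $E<S/2$. If $\|N(0)\|_2<\|W^2\|_2$, the solution scatters. If $\|N(0)\|_2>\|W^2\|_2$, then in each time direction it either blows up in finite time or \emph{grows up}, that is, it is global and unbounded in the energy space. For the energy-critical nonlinear Schr\"odinger equation (NLS), the corresponding theorem of Kenig and Merle \cite{KM} has no grow-up alternative for radial data of finite mass.

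The scattering half has since been freed from symmetry. Global existence is due to Candy, Herr and Nakanishi \cite{CHN2}, and scattering to Candy and Nakanishi \cite{CN}, after a reduction by Candy \cite{C}. The other half is listed in \cite{CN} as a remaining question. Particular blow-up solutions on $\R^4$ were constructed by Krieger and Schmid \cite{KS}. In two and three dimensions, the alternative of blow-up or grow-up for radial solutions goes back to Merle \cite{Me} for negative energy, and in three dimensions it was extended in \cite{GNW,GN26}. Very recently Liu \cite{Liu} excluded grow-up for radial solutions of negative energy in dimensions two and three.

Our main result strengthens the second half of the theorem in \cite{GN} in three ways: it excludes grow-up in the radial case, it gives the original conclusion without symmetry, and it includes the threshold energy.

\begin{thm}\label{main}
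Let $(u,N)$ be a solution of \eqref{Zak} in $H^1(\R^4)\times L^2(\R^4)$ with maximal interval $I\ni0$, such that
\EQ{\label{hyp}
 E_Z(u,N)\le E_Z(W,W^2),\qquad \|N(0)\|_2>\|W^2\|_2.}
\begin{enumerate}
\item If the initial data are radial, then $I$ is bounded.
\item For general data, if $\sup I=\I$ then $\limsup_{t\to\I}\|\na u(t)\|_2=\I$. The same holds for negative time.
\end{enumerate}
\end{thm}

Combined with \cite[Theorem 1.1]{CN}, which is case (a) below, and with Lemma \ref{lem:inv}, this gives the following.

\begin{cor}
Every solution of \eqref{Zak} in $H^1\times L^2$ with $E_Z(u,N)<E_Z(W,W^2)$ satisfies exactly one of the following.
\begin{enumerate}
\item[(a)] $\|N(t)\|_2<\|W^2\|_2$ on $I=\R$, and it scatters in $H^1\times L^2$ as $t\to\pm\I$.
\item[(b)] $\|N(t)\|_2>\|W^2\|_2$ on $I$, and it blows up or grows up in each time direction. If it is radial, it blows up in finite time in both directions.
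\end{enumerate}
\end{cor}

\begin{rem}
The energy bound in \eqref{hyp} is optimal. The free waves $(0,e^{itD}\psi)$ with $\|\psi\|_2^2>S$ are global and bounded, and their energies fill $(S/2,\I)$.
\end{rem}

\begin{rem}
One would like to have (1) without symmetry. We do not prove this: the proof of (2) uses a uniform bound on the solution throughout. For the cubic NLS on $\R^3$, such a statement appears in the recent preprint \cite{Y}. We also make no claim about scattering at the threshold energy, or about the size of the norm near a finite blow-up time.
\end{rem}

\subsection{Concentration set of bounded solutions}
For NLS, non-radial grow-up results are due to Holmer and Roudenko \cite{HR} and to Du, Wu and Zhang \cite{DWZ}. They rest on the relation between the momentum and the motion of the mass. As explained in \cite{CN}, the Zakharov system has no known center of mass with conserved velocity, and a virial centered at a moving point contains the product of its velocity and the wave momentum. In our setting there may also be several such points, with arbitrarily small scales. We avoid following them by using the next theorem, which has no restriction on the energy.

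\begin{thm}\label{thm:set}
Let $(u,N)$ be a solution of \eqref{Zak} on $[0,\I)$ that is bounded in $H^1\times L^2$, and let $\e>0$. There is $C_\e<\I$, depending on the solution, with the following property. For every $T\ge2$ there is a union $G\subset\R^4$ of at most $C_\e T$ unit balls such that
\EQ{\label{off G}
 \Big|\int \re N(t)\,f\bar g\,dx\Big|\le\e\|f\|_{H^1}\|g\|_{H^1}}
for all $t\in[2,T]$ and all $f,g\in H^1$ with $f=0$ on $G$.
\end{thm}

Thus $G$ looks at most one dimensional at the scales between $1$ and $T$. Three directions are left in which to dilate, and this suffices for the virial argument. We realize such a dilation by a time independent vector field of size $o(T)$, built from the logarithm of a solution of the heat equation. Its derivative is far from isotropic, so the sharp threshold requires an anisotropic variational estimate, Lemma \ref{lem:aniso}.

Several ideas come from earlier work. The local virial identity is Merle's \cite{Me}, with an additional term of the kind used in \cite{CN,GN26}. Lemma \ref{lem:cone} is Liu's shrinking radius argument \cite{Liu}. His weight produces the error $R^{-2}\|xu^2\|_2^2$, which on $\R^4$ is of the same order as $R^{-2}\|\na u\|_2^2$ and cannot be absorbed as $R\to0$; the additional term lets us avoid it. At the threshold we compare the localization error with the distance to the ground states, as Duyckaerts and Merle \cite{DM} did for NLS. Lemma \ref{lem:past} plays the role of a reduced Duhamel formula \cite{TVZ}. The convexity used in Lemma \ref{lem:weight} is the flat case of Hamilton's inequality \cite{Ha}, and testing a stress tensor with fields transversal to a thin set is familiar from geometric measure theory \cite{AS}.

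\subsection{Outline of paper}
Section \ref{sect:pre} collects the known results that we use and the virial identity. Theorem \ref{thm:set} is proved in Section \ref{sect:set}. Section \ref{sect:var} contains the variational estimates. It reduces both parts of Theorem \ref{main} to the time integrability of one positive functional. This is proved for radial solutions in Section \ref{sect:rad}, which is independent of Section \ref{sect:set}, and for bounded solutions in Section \ref{sect:gen}.

\section{Preliminaries}\label{sect:pre}
\subsection{Notation}
We write
\[
 n:=\re N,\quad \Phi:=D^{-1}\im N,\quad v:=\na\Phi,\quad \rho:=|u|^2,\quad j:=\im(u\na\bar u).
\]
Then $\|N\|_2^2=\|n\|_2^2+\|v\|_2^2$, and \eqref{Zak} gives
\EQ{\label{loc}
 \dot\rho=-2\na\cdot j,\qquad \dot n=\na\cdot v,\qquad\dot\Phi=n-\rho.}
For a real symmetric matrix $A$ and $\zeta\in\mathbb C^4$, let $A[\zeta]:=\bar\zeta\cdot A\zeta$. Scalars are identified with multiples of the identity matrix.

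For $k\in2^\Z$, let $f_k=P_kf$ be the Littlewood--Paley piece, defined by a real radial symbol supported in $k/2\le|\xi|\le2k$. We define $f_{\le k}$ and $f_{>k}$ as usual, and put $\tilde P_k:=P_{k/2}+P_k+P_{2k}$. The kernel $h_{k,\tau}$ of $e^{i\tau D}DP_k$ satisfies the standard bounds
\EQ{\label{disp}
 \|h_{k,\tau}\|_2\lec k^3,\qquad \|h_{k,\tau}\|_\I+k^{-1}\|\p_\tau h_{k,\tau}\|_\I\lec k^5(1+k|\tau|)^{-3/2}.}

\subsection{Known results}
Solutions are understood as in \cite[Definition 7.1]{GN}: they belong to $C(I;H^1\times L^2)$, with $u\in L^2_{\rm loc}(I;B^{1/2}_{4,2})$. Each initial datum has a unique maximal solution, which conserves $M$, $E$ and radial symmetry. By continuous dependence and persistence of regularity, on each compact subinterval it is a limit in $C_t(H^1\times L^2)$ of solutions in $C_t(H^3\times H^2)$. See \cite{BGHN}, \cite[Proposition 7.2]{GN} and \cite{CHN1}. Since $(\bar u,\bar N)(-t)$ is also a solution, we consider only positive time.

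Let $W_{\la,y}:=\la^{-1}W((x-y)/\la)$. The sharp Sobolev inequality, with the remainder of Bianchi and Egnell \cite{BE}, states that for real $f\in\dot H^1(\R^4)$
\EQ{\label{BE}
 d(f):=\|\na f\|_2^2-\sqrt S\|f\|_4^2\gtrsim\inf_{c\in\R,\,\la>0,\,y\in\R^4}\|\na(f-cW_{\la,y})\|_2^2.}
In particular $d(f)\ge d(|f|)\ge0$ for complex $f$, and $d(f)>0$ if $0\ne f\in H^1$.

We also use the endpoint Strichartz estimate with a static potential, due to Mizutani \cite{Mi}; see \cite[Lemma 1.3]{GN}. If $V\in L^2(\R^4;\R)$ satisfies
\EQ{\label{form}
 \Big|\int V|f|^2dx\Big|\le\tfrac12\|\na f\|_2^2\qquad(f\in H^1),}
then for all $\tau>0$ and $f\in C([0,\tau];L^2)$
\EQ{\label{Stz}
 \|f\|_{L^2(0,\tau;L^4)}\le C_V\big(\|f(0)\|_2+\|(i\p_t-\De-V)f\|_{L^2(0,\tau;L^{4/3})}\big).}

\subsection{Virial identity}
Let $a$ be a smooth gradient field on $\R^4$ with $\na a$ and $\na^2a$ bounded, and let $b$ be a bounded Lipschitz function. We always write
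\[
 A:=\na a,\qquad \si:=\na\cdot a,\qquad \beta:=\si/2-b,
\]
and define the following functional, which is linear in $(a,b)$:
\EQ{\label{def F}
 F_{a,b}:=\int2A[\na u]+\beta n^2+(A-\beta)[v]-(\tfrac\si2+\beta)n\rho+\tfrac12\na\si\cdot\na\rho\,dx.}

\begin{lem}\label{lem:vir}
Assume also that $a$ is bounded. Let $\Pi=P_{>\kappa}$ with $\kappa\in2^\Z$, or let $\Pi=1$ and $b$ be compactly supported. Then for every solution, $\V:=\int a\cdot(j-nv)-bn\,\Pi\Phi\,dx$ is $C^1$ in time, and
\EQ{\label{vir}
 \dot\V=F_{a,b}+\int(\Pi\Phi)v\cdot\na b+b\big[n(1-\Pi)(n-\rho)-v\cdot(1-\Pi)v\big]dx.}
\end{lem}
\begin{proof}
For regular solutions we have, summing over $q$,
\begin{align*}
 \p_tj_p&=-2\p_q\re(\p_p\bar u\,\p_qu)+\tfrac12\p_p\De\rho+\rho\,\p_pn,\\
 \p_t(nv_p)&=\p_q(v_pv_q)+\tfrac12\p_p(n^2-|v|^2)-n\,\p_p\rho.
\end{align*}
Hence $\p_t\int a\cdot(j-nv)=F_{a,0}$. By \eqref{loc},
\[
 \p_t\int bn\,\Pi\Phi=\int bn\,\Pi(n-\rho)-bv\cdot\Pi v-(\Pi\Phi)v\cdot\na b.
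\]
Since $F_{a,0}=F_{a,b}+\int b(n^2-n\rho-|v|^2)$, we obtain \eqref{vir}. Both $\V$ and the right side of \eqref{vir} are continuous on $H^1\times L^2$, so the integrated identity extends to all solutions.
\end{proof}

\section{Concentration set of bounded solutions}\label{sect:set}
In this section we prove Theorem \ref{thm:set}. Let $\|u(t)\|_{H^1}+\|N(t)\|_2\le K$ for all $t\ge0$. Implicit constants may depend on $K$.

\subsection{A product estimate}
For $l\le m$, H\"older and Bernstein give
\[
 \|f_m\bar g_l\|_{3/2}\le\|f_m\|_2\|g_l\|_6\lec m^{-1}l^{1/3}\|\na f_m\|_2\|\na g_l\|_2,
\]
and this product has frequencies $\lec m$. Summing by Schur's test, and using the symmetry in $f,g$, we get
\EQ{\label{prod}
 \sum_kk^{2/3}\|\tilde P_k(f\bar g)\|_{3/2}\lec\|\na f\|_2\|\na g\|_2.}
If $\|V\|_2\le K$ and $\|V_k\|_\I\le\eta k^2$ for all $k$, then $\|V_k\|_3\lec\eta^{1/3}k^{2/3}$. So there is $\eta_0=\eta_0(K)\in(0,1)$ such that these conditions with $\eta\le\eta_0$ imply \eqref{form}.

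\subsection{Waves from the remote past}
The next lemma shows that sources in the remote past cannot focus the wave component.

\begin{lem}\label{lem:past}
For $k\in2^\Z$, $\Theta\ge1$ and $t\ge\Theta/k$,
\[
 k^{-2}\|e^{i\Theta D/k}N_k(t-\Theta/k)\|_\I\lec\|N_k(0)\|_2+\Theta^{-1/8}.
\]
\end{lem}
\begin{proof}
The function on the left is $e^{itD}N_k(0)-i\int_0^{t-\Theta/k}h_{k,t-s}*\rho(s)\,ds$. The first term is bounded by Bernstein's inequality. For the second, fix $x_0$ and put $h(s,x):=h_{k,t-s}(x_0-x)$. By a dyadic decomposition in time, it suffices to prove
\EQ{\label{piece}
 \Big|\int_J\int h\rho\,dx\,ds\Big|\lec k^2\theta^{-1/8}}
for $\theta\ge1$ and intervals $J\subset[0,t]$ on which $\theta\le k(t-s)\le2\theta$. We have $|J|\le\theta/k$, and by \eqref{disp},
\[
 \|h\|_\I+k^{-1}\|\p_sh\|_\I\lec k^5\theta^{-3/2},\qquad\|h\|_4\lec k^4\theta^{-3/4}\qquad\text{on }J.
\]
Choose a dyadic $l\le k/8$ with $l\sim k\theta^{-3/8}$, and write
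\[
 \rho=|u_{>l}|^2-|u_{\le l}|^2+\bar u_{\le l}u+u_{\le l}\bar u.
\]
A product of two functions with frequencies in $|\xi|\le k/4$ is orthogonal to $h$. Hence the second term does not contribute, and the first contributes at most a constant times
\[
 \frac\theta k\cdot k^5\theta^{-3/2}\cdot\frac1l\cdot\frac1k\sim k^2\theta^{-1/8}.
\]

The last two terms are exchanged by conjugation, so we treat only the third. The function $f:=h\bar u_{\le l}$ has frequencies in $k/4\le|\xi|\le3k$. By the equation for $u$,
\[
 \int fu\,dx=\int(\De^{-1}f)(i\p_su-nu)\,dx.
\]
Since $\|nu\|_{4/3}\lec1$ and $\|u_{\le l}\|_\I\lec l$, the term with $nu$ contributes
\[
 \lec\frac\theta k\cdot k^{-2}\cdot k^4\theta^{-3/4}\cdot l\sim k^2\theta^{-1/8}.
\]
In the other term we integrate by parts in $s$. The equation gives $\|\p_su_{\le l}\|_2\lec l$, and $\|u_{\le l}\|_2\lec1$. Hence $\|f\|_2+k^{-1}\|\p_sf\|_2\lec k^5\theta^{-3/2}$. Moreover $|\int(\De^{-1}g)u|\lec k^{-3}\|g\|_2\|\na u\|_2$ whenever $g$ has frequencies $\sim k$. So the boundary terms are $O(k^2\theta^{-3/2})$ and the remaining integral is $O(k^2\theta^{-1/2})$. This proves \eqref{piece}.
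\end{proof}

\subsection{Propagation of peaks}
Fix $\eta\in(0,\eta_0]$. We call $(t,x,k)\in[0,\I)\times\R^4\times2^\Z$ a \emph{peak} if $|N_k(t,x)|\ge\eta k^2$.

\begin{lem}\label{lem:parent}
There is $L\ge1$, depending on $\eta$ and the solution, such that for every peak $(t,x,k)$ with $t\ge1$ and $k\ge L$ there is a peak $(t',x',k')$ with
\EQ{\label{parent}
 \frac1{Lk}\le t-t'\le\frac Lk,\qquad|x-x'|\le\frac Lk,\qquad\frac kL\le k'\le Lk.}
\end{lem}
\begin{proof}
Otherwise, for each $m\in\mathbb N$ there is a peak $(t_m,x_m,k_m)$ violating the claim with $L=m$. For $-m\le t\le0$ define
\[
 (u^m,N^m)(t,x):=(k_m^{-1}u,\,k_m^{-2}N)(t_m+t/k_m,\,x_m+x/k_m).
\]
These functions are bounded in $\dot H^1\times L^2$, and
\[
 ik_m^{-1}\p_tu^m=\De u^m+(\re N^m)u^m,\qquad(i\p_t+D)N^m=D|u^m|^2.
\]
In particular $\p_tN^m$ is bounded in $\dot H^{-1}$. Along a subsequence, $N^m(t)$ converges weakly in $L^2$ to some $N^\I(t)$, locally uniformly in $t\le0$. As there is no peak satisfying \eqref{parent}, we have $\|P_kN^\I(t)\|_\I\le\eta k^2$ for all $k$ and all $t<0$.

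Let $\Omega$ be a ball and $g_m(t):=\|u^m(t)\|_{L^2(\Omega)}^2$. We claim that $g_m\to0$ in $L^1_{\rm loc}((-\I,0])$. Fix $t_*<0$ and $c>0$. The potential $V:=\re N^\I(t_*)$ satisfies \eqref{form}. Suppose that $U\in C([0,\tau];L^2_{\rm loc})$ solves $(i\p_s-\De-V)U=0$ with $\|\na U(s)\|_2\le K$ and $U(s)\in L^4$. Applying \eqref{Stz} to $\chi U$, where $\chi\in C_c^\I$ equals $1$ on $\Omega$, we get
\EQ{\label{mean}
 \frac1\tau\int_0^\tau\|U(s)\|_{L^2(\Omega)}^2ds\le C_{V,\Omega,K}\big(\tau^{-1}\|\chi\|_4^2+\|\na\chi\|_4^2+\|\De\chi\|_2^2\big).}
On $\R^4$, a logarithmic cut-off makes the last two norms as small as we like. We fix $\chi$ and then $\tau$ so that the right side is less than $c$.

Now let $s_m\to t_*$. The functions $u^m(s_m+s/k_m)$, $0\le s\le\tau$, are bounded in $\dot H^1$, and their $s$-derivatives are bounded in $\dot H^{-1}$. So each subsequence has a further subsequence converging in $C([0,\tau];L^2_{\rm loc})$. The potentials $\re N^m(s_m+s/k_m)$ converge weakly to $V$, so the limit is a function $U$ as in \eqref{mean}. It follows that, for large $m$ and all $t$ in a fixed neighborhood of $t_*$, the mean of $g_m$ over $[t,t+\tau/k_m]$ is less than $c$. Hence every weak-$*$ limit of the bounded sequence $g_m\ge0$ is at most $c$ near $t_*$. As $t_*$ and $c$ are arbitrary, the claim follows.

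Finally, for fixed $\Theta\ge1$, the Duhamel formula gives
\[
 \eta\le|P_1N^m(0,0)|\le\|e^{i\Theta D}P_1N^m(-\Theta)\|_\I+\int_{-\Theta}^0\big|(h_{1,-s}*|u^m(s)|^2)(0)\big|ds.
\]
The integral tends to $0$ by the claim, because $|u^m|^2$ is bounded in $L^2$ and the kernels are bounded in the Schwartz class. By Lemma \ref{lem:past}, the other term is $\lec\|N_{k_m}(0)\|_2+\Theta^{-1/8}$. Letting $m\to\I$ and then $\Theta\to\I$, we reach a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:set}}
Since $\|\p_tN_k\|_\I\lec k^3$ and the kernel of $P_k$ decays, there is $c_0=c_0(\eta,K)\in(0,1)$ such that every peak $(t,x,k)$ satisfies
\EQ{\label{persist}
 \|N(s)\|_{L^2(B(x,1/(c_0k)))}\ge c_0\qquad(s\ge0,\ |s-t|\le c_0/k).}
Let $\Gamma$ be the set of $x$ such that $(t,x,k)$ is a peak for some $t\in[2,T]$ and $k\ge\eta$. Put $R:=2L^2+1/(c_0\eta)$. We claim that
\EQ{\label{charge}
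 \int_0^{T+1}\|N(s)\|_{L^2(B(x,R))}^2ds\ge c_0^3L^{-2}\qquad(x\in\Gamma).}

Start from such a peak $(t_0,x_0,k_0)$ with $x_0=x$. As long as $k_i\ge L$ and $t_i>t_0-1$, let $(t_{i+1},x_{i+1},k_{i+1})$ be given by Lemma \ref{lem:parent}. The set $N([0,T])$ is compact in $L^2$, so the $k_i$ are bounded and the process stops. By \eqref{parent} we have $k_i\ge\eta$, $t_0-t_i\le2$ and $|x_i-x_{i+1}|\le L^2(t_i-t_{i+1})$. Thus the balls in \eqref{persist} all lie in $B(x,R)$.

If the last peak has $k_i<L$, then \eqref{persist} on $[t_i,t_i+c_0/L]$ gives \eqref{charge}. Otherwise $\sum_i(t_i-t_{i+1})\ge1$. In that case we use \eqref{persist} on the intervals $[t_i-c_0/(Lk_i),t_i]\subset[t_{i+1},t_i]$. Their lengths are at least $c_0L^{-2}(t_i-t_{i+1})$, so \eqref{charge} follows again.

By \eqref{charge}, a $2R$-separated subset of $\Gamma$ has at most $K^2c_0^{-3}L^2(T+1)$ points. Hence the $\eta^{-2}$-neighborhood of $\Gamma$ is contained in a union $G$ of at most $CT$ unit balls, with $C$ independent of $T$.

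Let $t\in[2,T]$, $f=0$ on $G$, and $\|f\|_{H^1}=\|g\|_{H^1}=1$. We expand $\int nf\bar g=\sum_k\int n_k\tilde P_k(f\bar g)$. The frequencies $k<\eta$ contribute $O(\eta^2)$ by Bernstein. For $k\ge\eta$ we have $\|n_k\|_{L^3(\R^4\setminus\Gamma)}\lec\eta^{1/3}k^{2/3}$, so the integrals over $\R^4\setminus\Gamma$ sum to $O(\eta^{1/3})$ by \eqref{prod}. On $\Gamma$, the decay of the kernel gives $\|\tilde P_k(f\bar g)\|_{L^2(\Gamma)}\lec\eta^2/k$, which sums to $O(\eta)$. Choosing $\eta$ small, we obtain \eqref{off G}. \qed

\section{Ground state constraint}\label{sect:var}
Let $\B$ be the set of $(u,N)\in H^1\times L^2$ with $E\le S/2$ and $\|N\|_2^2>S$. Put
\[
 X:=\|\na u\|_2^2,\qquad Y:=\|n\|_2^2,\qquad Z:=\int n\rho\,dx,\qquad\de:=Z-S.
\]
By H\"older and Sobolev, $Z\le\sqrt{Y/S}\,X$.

\begin{lem}\label{lem:inv}
If $E\le S/2$ and $\|N\|_2^2=S$, then $u=0$ and $E=S/2$. The set $\B$ is invariant under the flow. On $\B$ we have $X>S$, $Y>S$ and
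\EQ{\label{delta}
 \de=(X-S)+\tfrac12(Y-S)+\tfrac12\|v\|_2^2+(S/2-E)>0.}
\end{lem}
\begin{proof}
We have $Z-X=\frac12\|N\|_2^2-E$. If $E\le S/2$ and $\|N\|_2^2=S$, then $X\le Z\le\sqrt S\|u\|_4^2$. So $d(u)=0$ and $u=0$. On $\B$ we have $Z>X$, hence $u\ne0$ and $Y>S$. The invariance now follows from the conservation laws and continuity. Finally
\[
 (\sqrt{Y/S}-1)X\ge Z-X\ge\tfrac12(Y-S)
\]
gives $X\ge\frac S2(\sqrt{Y/S}+1)>S$. The identity in \eqref{delta} is the definition of $E$.
\end{proof}

\subsection{Near the ground states}
By \eqref{delta}, $\de$ can be small only if $E$ is close to $S/2$. In this subsection, constants may depend on $M$. Let $w:=j/|u|$, with $w:=0$ where $u=0$. Then $A[\na u]=A[\na|u|]+A[w]$ almost everywhere.

\begin{lem}\label{lem:near}
On $\B$ we have
\EQ{\label{small}
 \|w\|_2+\|v\|_2+\|n-\rho\|_2\lec\de.}
There is $\de_0=\de_0(M)\in(0,1/2)$ such that, if $\de\le\de_0$, then some $Q=W_{\la,y}$ satisfies
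\EQ{\label{close}
 \|\na(|u|-Q)\|_2+\|n-Q^2\|_2+\|\na(\rho-Q^2)\|_1\lec\de,\qquad\la^2\log(1/\de)\lec1,}
and, for every measurable $0\le\psi\le1$ with $\psi=1$ on $B(y,1)$,
\EQ{\label{center}
 \int\psi n\rho\,dx\ge S/2.}
\end{lem}
\begin{proof}
Completing squares, we have
\[
 0\ge E-\tfrac S2=d(|u|)+\|w\|_2^2+\tfrac12\|n-\rho\|_2^2+\tfrac12\|v\|_2^2-\tfrac12(\|\rho\|_2-\sqrt S)^2.
\]
By \eqref{delta}, $\sqrt S\|\rho\|_2\le X\le S+\de$ and $\|\rho\|_2\ge Z/\sqrt Y\ge(S+\de)/\sqrt{S+2\de}\ge\sqrt S$. So the last square is $O(\de^2)$. This gives \eqref{small} and $d(|u|)\lec\de^2$.

For small $\de$, \eqref{BE} yields $c$ and $Q$ with $\|\na(|u|-cQ)\|_2\lec\de$. Here $c=1+O(\de)$, because $|u|\ge0$ and $\|\rho\|_2=\sqrt S+O(\de)$. Thus $f:=|u|-Q$ satisfies $\|\na f\|_2\lec\de$, and so $\|\rho-Q^2\|_2+\|n-Q^2\|_2\lec\de$.

Let $r:=|x-y|$ and $\Omega:=\{r<\la/\de\}$. By Hardy's inequality, $\|f\|_{L^2(\Omega)}\lec\la$, whereas $\|Q\|_{L^2(\Omega)}^2\sim\la^2\log(1/\de)$. Since $\|u\|_2^2=M$, the bound on $\la$ follows. Next, $\frac12\na(\rho-Q^2)=|u|\na f+f\na Q$, and $|\na Q|\lec\la(\la+r)^{-3}$ gives
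\begin{align*}
 \|f\na Q\|_{L^1(\Omega)}&\le\|f/r\|_2\|r\na Q\|_{L^2(\Omega)}\lec\de\la\sqrt{\log(1/\de)}\lec\de,\\
 \|f\na Q\|_{L^1(\Omega^c)}&\le\|u\|_2\|\na Q\|_{L^2(\Omega^c)}+\|Q\na Q\|_{L^1(\Omega^c)}\lec\de+\la\de.
\end{align*}
This proves \eqref{close}. Finally $\|n\rho-Q^4\|_1\lec\de$, and $\la\to0$ as $\de\to0$, which gives \eqref{center}.
\end{proof}

Near the ground states, the coefficients of the virial may be frozen at the center.

\begin{lem}\label{lem:freeze}
Let $(u,N)\in\B$ with $\de\le\de_0$, and let $y$ be as above. If $\|A\|_\I+\|b\|_\I\lec1$ and $\|\na^2a\|_\I+\|\na b\|_\I\lec\gamma\le1$, then
\[
 |F_{a,b}-F_{A(y)x,\,b(y)}|\lec\sqrt\gamma\,\de+\de^2.
\]
\end{lem}
\begin{proof}
The difference is $F_{a',b'}$ with $a':=a-A(y)x$ and $b':=b-b(y)$. We have $|\na a'|+|b'|\lec\min(1,\sqrt{\gamma r})$, where $r=|x-y|$. The functional $F_{a',b'}$ vanishes at $(Q,Q^2)$, as one sees by multiplying $-\De Q=Q^3$ by $2a'\cdot\na Q+(\na\cdot a')Q$. Expanding around $(Q,Q^2)$ with \eqref{small} and \eqref{close}, we obtain
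\[
 |F_{a',b'}|\lec\de^2+\de\,\big\|\sqrt{\gamma r}\,(|\na Q|+Q^2)\big\|_2+\gamma\|\na(\rho-Q^2)\|_1\lec\de^2+\de\sqrt{\gamma\la}+\gamma\de.\qedhere
\]
\end{proof}

Both parts of Theorem \ref{main} will be proved by contradicting the next lemma.

\begin{lem}\label{lem:nonint}
Every solution in $\B$ on $[0,\I)$ satisfies $\int_0^\I\de(t)\,dt=\I$.
\end{lem}
\begin{proof}
Suppose that the integral is finite. Let $\chi\in C_c^\I$ equal $1$ near $0$. By \eqref{loc} and \eqref{small},
\[
 \Big|\p_t\int\chi(x/R)\rho\,dx\Big|\lec R^{-1}\|u\|_2\|w\|_2\lec\de/R.
\]
So for some large $R$ we have $\int\chi(x/R)\rho\,dx\ge M/2>0$ for all $t\ge0$. On the other hand $\de(t_m)\to0$ along some sequence. Since $Q\lec\la^{1/2}|x-y|^{-3/2}$, \eqref{close} shows that $u(t_m)\to0$ in $L^2_{\rm loc}$, a contradiction.
\end{proof}

\subsection{An anisotropic estimate}
The virial has the right sign on $\B$ even for dilations that slightly contract one direction.

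\begin{lem}\label{lem:aniso}
Let $(u,N)\in\B$ with $\|u\|_{H^1}+\|N\|_2\le K$. Assume $-4\le A\le0.99$ and $\gamma:=\|\na^2a\|_\I\le1$, and define $b$ by
\EQ{\label{def b}
 \beta=\si/2-b=\min(2-\si/2,\ 2/3).}
Suppose that, for some $\e\in[0,1]$, we have $|\int nf\bar u|\le\e\|f\|_{H^1}$ for all $f\in H^1$ vanishing on $\{\si\ge2.7\}$. Then
\[
 F_{a,b}\le-c_*\de+C(\e+\sqrt\gamma)/\de,
\]
where $c_*,C>0$ depend only on $K$.
\end{lem}
\begin{proof}
Put $e:=\e+\sqrt\gamma$ and $\xi:=\de/Z\in(0,1)$. Then $(1-\xi)Z=S$ and $\xi\sim\de$. Let
\[
 B:=1-\xi A,\qquad X':=\int B[\na u],\qquad Y':=\int(1-\xi\beta)n^2,
\]
so that $0.01\le B\le5$. The Lipschitz function $\si/2+\beta-2$ vanishes where $\si\ge8/3$. Hence $\int(\si/2+\beta)n\rho=2Z+O(e)$. The last term of \eqref{def F} is $O(\gamma)$. Since $1-\xi(A-\beta)\ge0$, we may drop the terms in $v$ and obtain
\EQ{\label{comb}
 E-\tfrac\xi2F_{a,b}\ge X'+\tfrac12Y'-S-Ce.}

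We first prove a Sobolev inequality for $X'$. Let $m:=(\det B)^{1/4}$. If $B$ is constant, a linear change of variables gives $m\|f\|_4^2\le S^{-1/2}\int B[\na f]$. In general, take a partition $\sum_i\chi_i^2=1$ with bounded overlap, supports of diameter $O(\gamma^{-1/2})$, and $|\na\chi_i|\lec\sqrt\gamma$. On each support, $B$ and $m$ vary by $O(\sqrt\gamma)$. Also $\sum_iB[\na(\chi_iu)]=B[\na u]+O(\gamma\rho)$. Therefore
\EQ{\label{varSob}
 \|m\rho\|_2\le\sum_i\big\|m|\chi_iu|^2\big\|_2\le S^{-1/2}X'+C\sqrt\gamma.}

Next consider a point where $\si\ge2.68$. There $\beta=2-\si/2\in[0.02,0.66]$. Let $\alpha_1,\dots,\alpha_4$ be the eigenvalues of $A$ and $z:=\xi/(1-\xi)$. We have $1-\xi\alpha=(1-\xi)(1+(1-\alpha)z)$ for any $\alpha$. The numbers $1-\alpha_i$ are positive with sum $2\beta$. Hence
\begin{align*}
 (1-\xi\beta)^2\det B&\ge(1-\xi)^6(1+(1-\beta)z)^2(1+2\beta z)\\
 &\ge(1-\xi)^6\big[(1+z)^2+\beta(2-3\beta)z^2\big]\\
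 &=(1-\xi)^4\big[1+\beta(2-3\beta)\xi^2\big].
\end{align*}
Thus $m\sqrt{1-\xi\beta}\ge(1-\xi)(1+c\xi^2)$ at such points, with an absolute $c>0$.

Let $0\le\zeta\le1$ be a smooth function of $\si$ that vanishes for $\si\le2.68$ and equals $1$ for $\si\ge2.7$. By assumption $\int\zeta n\rho=Z+O(e)$. Cauchy--Schwarz and \eqref{varSob} give
\[
 (1+c\xi^2)S-Ce\le(1+c\xi^2)(1-\xi)\int\zeta|n|\rho\le\sqrt{Y'}\,\|m\rho\|_2\le\sqrt{Y'/S}\,X'+Ce.
\]
By the arithmetic-geometric mean inequality,
\[
 X'+\tfrac12Y'\ge\tfrac32\big(X'\sqrt{Y'}\big)^{2/3}\ge\tfrac32S+c'\xi^2-Ce
\]
for some $c'>0$. Inserting this into \eqref{comb} and using $E\le S/2$, we get $\xi F_{a,b}\le-2c'\xi^2+Ce$. This is the claim, since $\xi\sim\de$.
\end{proof}

\section{Finite time blow-up in the radial case}\label{sect:rad}
Let $(u,N)$ be a radial solution in $\B$. In this section constants may depend on $M$ and $E$. Put
\[
 H:=X+\tfrac12\|N\|_2^2=E+Z,\qquad\text{so that}\quad S\le H\le2S+\de,\quad3E-H\le-\de.
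\]
Fix a smooth radial $\chi$ with $\chi=1$ for $r=|x|\le1$, $\chi=0$ for $r\ge10$, and $0\le-r\chi'\le1/2$. This is possible because $\log10>2$. Let $\chi_R:=\chi(\cdot/R)$. We apply Lemma \ref{lem:vir} with $a=\chi_Rx$, $b=\chi_R$ and $\Pi=1$, and write
\[
 \V_R:=\int\chi_R\,[x\cdot(j-nv)-n\Phi]\,dx.
\]
With $\theta:=-r\p_r\chi_R\in[0,1/2]$, we have $A\le\chi_R$ and $\si=4\chi_R-\theta$. Hence
\[
 \beta=\chi_R-\theta/2\le1,\qquad A-\beta\le1/4,\qquad\si/2+\beta=3\chi_R-\theta.
\]
Hardy's inequality $\|\Phi/r\|_2\le\|v\|_2$ gives $|\int\Phi v\cdot\na b|\le\frac12\|v\|_2^2$. The radial Sobolev inequality $r^3|u|^2\lec\|u\|_2\|\na u\|_2$ gives
\EQ{\label{ext}
 \int_{|x|>R}|n|\rho\,dx\le\|n\|_2\|u\|_2\|u\|_{L^\I(|x|>R)}\lec R^{-3/2}H^{3/4}.}
Also $\int\na\si\cdot\na\rho=-\int\rho\De\si=O(R^{-2})$. Since $2X+Y+\frac34\|v\|_2^2-3Z\le3E-H$, we conclude that for all $R>0$
\EQ{\label{radvir}
 \p_t\V_R\le3E-H+C(R^{-3/2}H^{3/4}+R^{-2}).}

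\begin{lem}\label{lem:mono}
If $R$ is large enough, then $\p_t\V_R\le-\de/2$ on the whole existence interval.
\end{lem}
\begin{proof}
Let $\de_1\le\de_0$ be a small constant. Suppose first that $\de\le\de_1$. For large $R$, \eqref{center} and \eqref{ext} show that $|y|\le R$, so that $A(y)=1$ and $b(y)=1$. Now $F_{x,1}=2X+Y-3Z\le3E-H\le-\de$. By Lemma \ref{lem:freeze} with $\gamma=1/R$ and by \eqref{small},
\[
 \p_t\V_R\le-\de+C(R^{-1/2}\de+\de^2).
\]
This is at most $-\de/2$ if $\de_1$ is small and $R$ is large. If $\de\ge\de_1$, then $H\lec\de/\de_1$, and the claim follows from \eqref{radvir} after enlarging $R$.
\end{proof}

\begin{lem}\label{lem:cone}
If the solution exists on $[0,\I)$, then $\inf_{t\ge0}\V_{R_0}(t)>-\I$ for every $R_0>0$.
\end{lem}
\begin{proof}
The function $\V_R(t)$ is $C^1$ in $(R,t)$. By Cauchy--Schwarz and Hardy,
\[
 |\V_R|/R+|\p_R\V_R|\le C_1H.
\]
Put $\nu:=1/(12C_1)$, fix $t_0\ge0$, and let $R=R(t):=R_0-\nu(t-t_0)$. By Young's inequality, $CR^{-3/2}H^{3/4}\le H/2+C'R^{-6}$. So \eqref{radvir} gives, as long as $R>0$,
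\[
 \frac d{dt}\big[R^6\V_R\big]\le R^6\big(3E-H/2+6\nu C_1H\big)+C(1+R^4)\le C(1+R_0^6).
\]
The time $t_0+R_0/\nu$ lies in the existence interval, so $R^6\V_R\to0$ as $t$ approaches it. Integrating, we get $R_0^6\V_{R_0}(t_0)\ge-C(1+R_0^6)R_0/\nu$, uniformly in $t_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (1)]
If $\sup I=\I$, the two lemmas give $\int_0^\I\de\,dt<\I$. This contradicts Lemma \ref{lem:nonint}.
\end{proof}

\section{Grow-up without symmetry}\label{sect:gen}
We prove Theorem \ref{main} (2) by contradiction. Suppose that $(u,N)$ is a solution in $\B$ on $[0,\I)$ with $\|\na u\|_2$ bounded. Since $\frac12\|N\|_2^2\le E+S^{-1/2}\|N\|_2X$, there is $K$ with $\|u(t)\|_{H^1}+\|N(t)\|_2\le K$ for all $t\ge0$. Constants may now depend on $K$.

\subsection{A weight adapted to the concentration set}

\begin{lem}\label{lem:weight}
Let $C_0>0$, and let $T$ be large depending on $C_0$. For any points $x_1,\dots,x_J\in\R^4$ with $1\le J\le C_0T$, there is a smooth gradient field $a$ such that
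\begin{gather*}
 -4\le A\le0.99\ \text{ on }\R^4,\qquad\si\ge2.7\ \text{ on }\bigcup_iB(x_i,3),\\
 \|a\|_\I\lec T(\log T)^{-1/2},\qquad\|\na^2a\|_\I\lec T^{-0.21}(\log T)^{3/2}.
\end{gather*}
\end{lem}
\begin{proof}
Let $s_0:=T^{0.42}$, $s_1:=(T/\log T)^2$ and $\ell:=\log(s_1/s_0)=(1.58+o(1))\log T$. Define
\[
 \mu_s(x):=1+\frac1J\sum_{i=1}^J\Big(\frac{s_1}s\Big)^2e^{-|x-x_i|^2/(4s)},\qquad a:=-\frac{1.98}\ell\int_{s_0}^{s_1}\na\log\mu_s\,ds.
\]
The function $e^{|x|^2/(4s)}\mu_s$ is a sum of log-convex functions, hence log-convex. So $\na^2\log\mu_s\ge-1/(2s)$, which gives $A\le0.99$.

Since $\p_s\mu=\De\mu$, we have $\De\log\mu_s\le\p_s\log\mu_s$. Using $\mu_{s_1}\le2$, we obtain
\[
 \si\ge\frac{1.98}\ell\log\frac{\mu_{s_0}}{\mu_{s_1}}\ge\frac{1.98}\ell\log\frac{\mu_{s_0}}2.
\]
As $\mu_{s_0}\ge1$, this gives $\si\ge-1$ everywhere, and so $A\ge-4$. On $B(x_i,3)$ we have $\mu_{s_0}\gtrsim e^{2\ell}/J$. There
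\[
 \si\ge1.98\,(2-1/1.58)-o(1)\ge2.7.
\]

Finally let $1\le p\le3$ and $s_0\le s\le s_1$. Distinguishing whether $|z|^2\le32s\log T$ or not, we see that
\[
 |\na^pe^{-|z|^2/(4s)}|\lec(s^{-1}\log T)^{p/2}\big(e^{-|z|^2/(4s)}+T^{-4}\big).
\]
Since $(s_1/s)^2\le T^4$, it follows that $|\na^p\mu_s|\lec(s^{-1}\log T)^{p/2}\mu_s$. Hence $|\na^p\log\mu_s|\lec(s^{-1}\log T)^{p/2}$, and the last two bounds follow.
\end{proof}

\subsection{Virial estimate}
Let $\e>0$ be a small constant, fixed below. For large $T$, let $G$ be given by Theorem \ref{thm:set}. Let $a$ be the field of Lemma \ref{lem:weight} for the centers of its balls, adding one ball if $G$ is empty. Define $b$ by \eqref{def b}, and put $\gamma:=\|\na^2a\|_\I$. Then $|b|\lec1$ and $|\na b|\lec\gamma$. Let $\V$ be as in Lemma \ref{lem:vir}, with $\Pi=P_{>\kappa}$ and $\kappa\sim T^{-0.205}$. Thus
\[
 \gamma/\kappa\to0,\qquad\kappa^5T\to0\qquad(T\to\I).
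\]
Below, $o(\cdot)$ refers to $T\to\I$ with $\e$ fixed, uniformly in $t\in[2,T]$.

\begin{lem}\label{lem:final}
If $\e$ is small and $T$ is large, then on $[2,T]$
\[
 \dot\V\le-c_*\de/4,\qquad|\V|\le o(T)\,\de.
\]
\end{lem}
\begin{proof}
By \eqref{small}, $|\V|\lec\|a\|_\I(\|w\|_2+\|v\|_2)+\kappa^{-1}\|v\|_2\le o(T)\de$.

Next we bound the remainder in \eqref{vir}. By the dispersive estimate, summed over the frequencies below $\kappa$, the kernel of $e^{i\tau D}D^2P_{\le\kappa}^2$ is $O(\kappa^6(1+\kappa|\tau|)^{-3/2})$. Since $\|\rho\|_1=M$,
\[
 \Big\|\int_0^te^{-isD}D\rho_{\le\kappa}(s)\,ds\Big\|_2^2\lec\int_0^T\!\!\int_0^T\frac{\kappa^6\,ds\,ds'}{(1+\kappa|s-s'|)^{3/2}}\lec\kappa^5T.
\]
Together with $\|N_{\le\kappa}(0)\|_2\to0$, this gives $\|N_{\le\kappa}(t)\|_2=o(1)$. By the standard commutator estimate,
\[
 \|(bn)_{\le\kappa}\|_2\lec\|n_{\le\kappa}\|_2+\gamma/\kappa=o(1).
\]
Hence, by \eqref{small},
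\[
 |\dot\V-F_{a,b}|\lec\frac\gamma\kappa\|v\|_2^2+\|(bn)_{\le\kappa}\|_2\|n-\rho\|_2+\|v\|_2\|v_{\le\kappa}\|_2\le o(1)\,\de.
\]

It remains to show that $F_{a,b}\le-c_*\de/2$. Fix $\de_1\le\de_0$ so small that the term of order $\de^2$ in Lemma \ref{lem:freeze} is at most $c_*\de/4$ for $\de\le\de_1$.

Suppose that $\de\ge\de_1$. Since $G\subset\{\si\ge2.7\}$, the hypothesis of Lemma \ref{lem:aniso} follows from \eqref{off G}, with $K\e$ in place of $\e$. That lemma gives the claim if $\e$ is small compared with $\de_1^2$ and $T$ is large.

Suppose that $\de<\de_1$. Then $B(y,2)$ meets $G$, provided that $\e$ is small. Otherwise \eqref{off G}, with $g=u$ and $f=\psi u$ for a cut-off $\psi$ supported in $B(y,2)$, would contradict \eqref{center}. Hence $\si(y)\ge2.7$. So Lemma \ref{lem:aniso} applies to the linear field $A(y)x$ with $\e=\gamma=0$, and gives $F_{A(y)x,\,b(y)}\le-c_*\de$. The claim now follows from Lemma \ref{lem:freeze} for large $T$.
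\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (2)]
By Lemma \ref{lem:final}, for $2\le t_1<t_2\le T$,
\[
 \int_{t_1}^{t_2}\de\,dt\le o(T)\,\big(\de(t_1)+\de(t_2)\big).
\]
Put $q_m:=\int_{2^m}^{2^{m+1}}\de\,dt$, and take $T=2^{m+2}$. Averaging over $t_1\in[2^{m-1},2^m]$ and $t_2\in[2^{m+1},2^{m+2}]$, we find $m_0$ such that
\[
 8q_m\le q_{m-1}+q_{m+1}\qquad(m\ge m_0).
\]
Suppose that $q_{m+1}>q_m/2$ for some $m\ge m_0$. Then $q_{m+2}>6q_{m+1}$, and by induction the sequence grows at least like $6^m$. This is impossible, since $\de$ is bounded and so $q_m\lec2^m$. Hence $q_{m+1}\le q_m/2$ for all $m\ge m_0$. Therefore $\int_0^\I\de\,dt<\I$, which contradicts Lemma \ref{lem:nonint}.
\end{proof}

\appendix
\section{Table of notation}
{\small
\begin{center}
\begin{tabular}{l|l|l}
\hline
symbols & description & defined in\\
\hline
$M,E,W,S$ & mass, energy, ground state and its size & Section 1.1\\
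$n,\Phi,v,\rho,j$ & real variables & Section 2.1\\
$d,\ W_{\la,y}$ & Sobolev deficit and optimizers & \eqref{BE}\\
$A,\si,\beta,F_{a,b},\V$ & virial weights and functionals & Section 2.3\\
$\B,X,Y,Z,\de,w$ & blow-up region and quantities on it & Section \ref{sect:var}\\
$H,\V_R$ & kinetic energy and radial virial & Section \ref{sect:rad}\\
\hline
\end{tabular}
\end{center}}

\end{document}
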